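\documentclass{amsproc}
\usepackage{amssymb}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\RN}{\mathrm{N}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\frc}{\mathfrak{c}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Power Saving in Additive Twists]{Power Saving in the Additive Twists of Fourier Coefficients for $\GL_4$ over Number Fields}
\author{Claude}
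\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a power saving, uniform in the additive character, for additively twisted sums of the Fourier coefficients of any unitary cuspidal representation of $\GL_4$ over any number field. The exponent is absolute, and the ramification is arbitrary. We deduce uniform cancellation in the corresponding sums over primes. In arbitrary rank we obtain a logarithmic saving.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Backgrounds}
Let $A_\pi(n)$ be the coefficients of the standard $L$-function of a unitary cuspidal representation $\pi$ of $\GL_r$ over $\mathbb Q$, and write $e(x)=e^{2\pi ix}$. By the Rankin--Selberg theory, the sum
\begin{equation}\label{eq:classical}
\sum_{n\leqslant T}A_\pi(n)e(\theta n)
\end{equation}
is $O(T)$. For $r\geqslant2$ it is conjectured to be $O(T^{1/2+\eps})$, uniformly in $\theta\in\mathbb R$. The case $r=2$ goes back to Wilton \cite{Wil}, and Miller \cite{Mil} obtained $O(T^{3/4+\eps})$ for $r=3$. Qi \cite{Qi} extended both bounds to number fields, for representations unramified at the finite places, and observed that the method gives nothing when $r\geqslant4$.

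The obstruction is as follows. A typical $\theta$ has to be approximated by a fraction of denominator $q\asymp T^{1/2}$. Vorono\"i summation then leads to a dual sum of length $q^r/T$, which for $r=4$ is as long as the original one. The best uniform bound for \eqref{eq:classical} in the literature for $r\geqslant 4$ is $O(T/\log T)$, due to Jiang, L\"u and Wang \cite{JLW}. The problem of a power saving is recorded in \cite[\S 2.2]{CS}. Here we solve it in rank four over every number field.

\subsection{Statement of Results}
Let $F$ be a number field of degree $N$ and $F_\infty=F\otimes\mathbb R$. Let $\frc$ be a fractional ideal, and $\varPi\subset F_\infty$ the parallelotope centred at zero spanned by a $\mathbb Z$-basis of $\frc$. Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_r$ over $F$, with $r\geqslant2$. We denote the coefficients of $L(s,\pi)$ and $-L'/L(s,\pi)$ by $A_\pi(\mathfrak a)$ and $\varLambda_\pi(\mathfrak a)$. Implied constants may depend on $F$, $\pi$, $\frc$, $\varPi$, $\eps$ and the weight functions, but never on $\theta$.

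\begin{thm}\label{thm:main}
Let $r=4$. For all $T\geqslant1$ and $\theta\in F_\infty$,
\[
\sum_{0\neq\gamma\,\in\,\frc\,\cap\,T\varPi}A_\pi(\gamma\frc^{-1})\,e(\Tr(\theta\gamma))\ll T^{337N/338+\eps}.
\]
\end{thm}

This is derived from the first part of a smoothed statement, in which the sides of the box may have different lengths.

\begin{thm}\label{thm:smooth}
Let $w\in C_c^\infty(F_\infty^\times)$, $t\in F_\infty^\times$ and $X=|\RN t|\geqslant 100$. For all $\theta\in F_\infty$,
\[
\sum_{\gamma\,\in\,\frc}A_\pi(\gamma\frc^{-1})\,e(\Tr(\theta\gamma))\,w(\gamma/t)\ll
\begin{cases}X^{337/338+\eps}&\text{if }r=4,\\ X\log\log X/\log X&\text{for every }r.\end{cases}
\]
\end{thm}

The power saving also supplies the linear estimates needed in Vinogradov's method.

\begin{thm}\label{thm:primes}
Let $r=4$ and $A>0$. In the setting of Theorem \ref{thm:smooth},
\[
\sum_{\gamma\,\in\,\frc}\varLambda_\pi(\gamma\frc^{-1})\,e(\Tr(\theta\gamma))\,w(\gamma/t)\ll_A X(\log X)^{-A}.
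\]
The implied constant is ineffective.
\end{thm}

Over $\mathbb Q$, such estimates are due to Fouvry and Ganguly \cite{FG} for $r=2$, and to Hou, Jiang and L\"u for $r=3$ (see the introduction of \cite{Ven}). For related sums in higher rank, see \cite{MZ}.

\subsection{Remarks}
When $\theta$ is well approximable, the functional equation suffices. Otherwise we write the sum as the integral of a cusp form against a Poincar\'e series $\sum_\bv\varPsi_\bv$, indexed by the primitive vectors of a lattice of rank four. The triangle inequality gives exactly the trivial bound, so we must show that distinct $\varPsi_\bv$ are almost orthogonal.

To this end we group the vectors into planes, and expand along the unipotent radical attached to a plane. A nondegenerate character of this radical is stabilized by a copy of $\SL_2$, as in \cite{JS2}. Each $\bv$ determines a unipotent subgroup of this $\SL_2$. Our main observation is that the spectrum of $\varPsi_\bv$ along that subgroup lies in a Bohr set defined by $\theta$. An uncertainty principle shows that such conditions for two different vectors are nearly incompatible.

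The use of $\SL_2$ over a finite ring for estimates of this kind is due to Shkredov \cite{Shk}. Our proof of the uncertainty principle is a variant of Pascadi's non-abelian amplification \cite{Pas} (see also \cite{BP}), and rests on the multiplicity principle of Sarnak and Xue \cite{SX}. The appearance of $\SL_2$ is akin to the reciprocity formula of \cite{BLM}. The logarithmic bound follows the approach of Montgomery and Vaughan \cite{MV}; for bounded multiplicative functions on number fields, see \cite{Sun}.

We have not optimized the exponent. We do not obtain a power saving for $r\geqslant5$, where the Bohr condition is no longer visible on the stabilizer.

\section{Notations for Number Fields}

Fix a finite set $S$ of places containing the archimedean ones, those dividing $\frc$, and those at which $F$ or $\pi$ ramifies. We take $S$ so large that the ring $R$ of $S$-integers is principal. Put $K=\prod_{v\in S}F_v$ and $\RN x=\prod_{v\in S}\|x\|_v$, where $\|\cdot\|_v$ is the normalized module. Then $\RN m=\#(R/m)$ for $0\ne m\in R$. Let $\psi$ be the standard character of $K$, equal to $e(-\Tr\,x)$ on $F_\infty$. The lattice $R$ is self-dual for $\psi$, and we give $K/R$ volume one.

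A real number $y>0$ is identified with the element of $K^\times$ equal to $y$ at the archimedean places and to $1$ elsewhere, so that $\RN y=y^N$. For $t\in K^\times$, we write $x\preccurlyeq t$ if $x/t$ lies in a fixed compact set. We use the following standard facts freely.
\begin{itemize}
\item[-] A coset of $qR$ in $K$ contains $O(1+\RN t/\RN q)$ elements $x\preccurlyeq t$.
\item[-] Every element of $K^\times$ is the product of a unit of $R$, a positive real number, and an element of a fixed compact subset of $K^\times$.
\item[-] A nonzero ideal of norm $X^{O(1)}$ has $O(X^\eps)$ divisors, and $O(X^\eps)$ generators $m\preccurlyeq X^{O(1)}$.
\end{itemize}
Sums over divisors, and sums restricted only by the norm, are taken over ideals.

For $0\neq m\in R$, let $\lambda(m)$ be the value of $A_\pi$ at the prime-to-$S$ part of $(m)$. Define $\varLambda_\pi(m)$ likewise, and $\mu_\pi(m)$ from $1/L(s,\pi)$. For $w\in C_c^\infty(K^\times)$, $t\in K^\times$ and $\theta\in K$, set
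\[
\CS(\theta,t)=\sum_{m\in R}\lambda(m)\psi(\theta m)w(m/t).
\]
We have $\CS(\theta,t)=\CS(\theta/\epsilon,\epsilon t)$ for $\epsilon\in R^\times$. We may therefore assume that $t=T$ is real, if we let $w$ vary in a bounded subset of $C_c^\infty(K^\times)$. All estimates below are uniform on such subsets. The sum is empty for small $T$ and bounded for bounded $T$. So let $T$ be large, and write $X=T^N$ and $\CS(\theta)=\CS(\theta,T)$.

Finally, put
\[
L_\theta=\{(q,T(q\theta-a)):q,a\in R\},\qquad
\frh=\frh(\theta)=\min_{0\neq z\in L_\theta}\prod_{v\in S}\max\{\|z_1\|_v,\|z_2\|_v\}.
\]
The points of the lattice $L_\theta$ are counted in Lemma \ref{lem:lattice}.

\section{Averages of Fourier Coefficients}

By \cite{MS}, the local parameters at $\mathfrak p$ of any unitary cuspidal representation of $\GL_r$ satisfy
\begin{equation}\label{eq:LRS}
|\alpha_j(\mathfrak p)|\leqslant\RN\mathfrak p^{1/2-1/(r^2+1)}.
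\end{equation}
For $x\geqslant2$, with all sums over $\RN m\leqslant x$, we also have
\begin{equation}\label{eq:RS}
\begin{gathered}
\sum|\lambda(m)|^2\ll x,\qquad \sum(|\mu_\pi|*|\lambda|)(m)^2\ll x\log^3x,\\
\sum|\varLambda_\pi(m)|\ll x,\qquad\sum|\varLambda_\pi(m)|^2\ll x\log x.
\end{gathered}
\end{equation}
Indeed, let $b_k=\sum_j\alpha_j(\mathfrak p)^k$. By Cauchy--Schwarz, the squared moduli of the coefficients of $\exp\sum b_ky^k/k$ are bounded by the coefficients of $\exp\sum|b_k|^2y^k/k$. The same holds with $2|b_k|$ in place of $b_k$. Thus the summands in the first line are bounded by the coefficients of $L^S(s,\pi\times\widetilde\pi)$ and of its fourth power. On $\mathrm{Re}\,s\geqslant1$ this $L$-function is holomorphic and nonzero, apart from a simple pole at $1$ \cite{JS1,Sha}. The Wiener--Ikehara theorem, applied to it and to its logarithmic derivative, now gives \eqref{eq:RS}.

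\begin{lem}\label{lem:major}
If $\frh<X$, then $\CS(\theta)\ll X^{1/2+\eps}\frh^{r/4}$.
\end{lem}

\begin{proof}
The minimum defining $\frh$ is attained with $q\neq0$. Write $\theta=a/q+\beta$ and $\eta_v=\max\{1,\|T\beta\|_v\}$, so that $\frh=\RN q\prod\eta_v$. Let $\mathcal G=(R/q)^\times\times K^\times$, with the probability measure on the first factor. As $R$ is principal, the characters of $\mathcal G/R^\times$ are the Hecke characters whose conductor outside $S$ divides $q$.

Write the summation variable as $m_0m$, where $(m,q)=1$ and $m_0$ runs over generators of the ideals dividing $q^\infty$. For fixed $m_0$, put
\[
\varOmega(x,y)=\psi(am_0x/q+\beta m_0y)\,w(m_0y/T),\qquad\widetilde\varOmega(\chi,s)=\int_{\mathcal G}\varOmega\,\chi\,\RN^s.
\]
Mellin inversion and a contour shift give
\begin{equation}\label{eq:Mellin}
\sum_{(m,q)=1}\lambda(m)\varOmega(m,m)=\int\widetilde\varOmega(\chi,\tfrac12)\,L^{S,q}(\tfrac12,\pi\otimes\chi)\,d\chi,
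\end{equation}
where the Euler factors at $S$ and $q$ are omitted. By Plancherel, $\int|\widetilde\varOmega(\chi,\frac12)|^2d\chi\ll X/\RN m_0$. Let $\mathfrak C$ denote the analytic conductor. Partial integration, and local constancy at the finite places, give for bounded real $s$ and any $A$
\begin{equation}\label{eq:decay}
\widetilde\varOmega(\chi,s)\ll_A(X/\RN m_0)^s\prod_{v\in S}(1+\mathfrak C(\chi_v)/\eta_v)^{-A}.
\end{equation}
Hence we may restrict to the set $\mathcal C$ of $\chi$ with $\mathfrak C(\chi_v)\leqslant X^\eps\eta_v$ for all $v\in S$.

For any numbers $\alpha(m)$ indexed by the ideals prime to $q$, we claim that
\begin{equation}\label{eq:sieve}
\int_{\mathcal C}\Big|\sum_{\RN m\leqslant x}\alpha(m)\chi(m)\Big|^2d\chi\ll X^\eps(\frh+x)\sum|\alpha(m)|^2.
\end{equation}
Let $\mathcal U=\{(1,y):\|y-1\|_v\leqslant cX^{-\eps}/\eta_v\text{ for all }v\}$, with $c$ small. Then $|\int_{\mathcal U}\chi|\gg\mathrm{vol}\,\mathcal U\gg X^{-O(\eps)}/\frh$ on $\mathcal C$. If $m'\in m\,\mathcal U\mathcal U^{-1}$, then $q\mid m'-m$ and $\|m'-m\|_v\ll\|m\|_v/\eta_v$. So the sets $m\,\mathcal U$ overlap $O(1+x/\frh)$ times in $\mathcal G/R^\times$. Plancherel for $\sum\alpha(m)1_{m\,\mathcal U}$ proves \eqref{eq:sieve}.

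On $\mathcal C$ we have $\mathfrak C(\pi\otimes\chi)\ll X^{O(\eps)}\frh^r$ by \cite{BH}. The approximate functional equation \cite[Theorem 5.3]{IK} then gives, after renaming $\eps$,
\[
L(\tfrac12,\pi\otimes\chi)\ll1+X^\eps\int_{\mathbb R}\Big|\sum_{\RN\mathfrak a\leqslant X^\eps\frh^{r/2}}\frac{A_{\pi\otimes\chi}(\mathfrak a)}{\RN\mathfrak a^{1/2+1/\log X+i\tau}}\Big|e^{-\tau^2/2}d\tau.
\]
By \eqref{eq:LRS}, the omitted Euler factors cost $O(X^\eps)$, and so does extracting the part of $\mathfrak a$ supported on $S$ and $q$. Thus \eqref{eq:sieve} and \eqref{eq:RS} yield $\int_{\mathcal C}|L^{S,q}(\frac12,\pi\otimes\chi)|^2d\chi\ll X^\eps\frh^{r/2}$. Apply Cauchy--Schwarz to \eqref{eq:Mellin}, and use $\sum_{m_0}|\lambda(m_0)|\RN m_0^{-1/2}\ll X^\eps$.
\end{proof}

\begin{lem}\label{lem:bilinear}
Let $\alpha,\beta$ be functions on the nonzero ideals of $R$, with $\alpha$ supported on norms in $[E,2E)$. Then
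\[
\Big|\sum_{m\in R}(\alpha*\beta)(m)\psi(\theta m)w(m/T)\Big|^2\ll\Big(\frac XE+\frac X\frh+E\Big)\sum_k|\alpha(k)|^2\sum_{\RN l\ll X/E}|\beta(l)|^2.
\]
\end{lem}

\begin{proof}
Put $t=E^{1/N}$. Choose generators $k$ of the ideals in the support of $\alpha$ with $t\preccurlyeq k\preccurlyeq t$, and write $m=kl$. Each ideal has $O(1)$ generators $l$ that occur. Apply Cauchy--Schwarz in $l$. By Poisson summation,
\[
\sum_{l\in R}\psi(\theta(k-k')l)\,w(kl/T)\overline{w(k'l/T)}\ll\frac XE\sum_{a\in R}\kappa\big(T((k-k')\theta-a)/t\big),
\]
with $\kappa$ a fixed rapidly decreasing function. For fixed $k$, Lemma \ref{lem:lattice} bounds the sum over $k'$ and $a$ by $O(1+E/\frh+E^2/X)$.
\end{proof}

\section{Poincar\'e Series for $\GL_4$}

In this section and the next, $r=4$. Put
\begin{equation}\label{eq:param}
D=X^{1/338},\quad Y=D^{112},\quad Q=Y^{1/N},\quad C=X/Y^2,\quad M=X/Y^3=D^2.
\end{equation}
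Let $G=\SL_4$ and $\varGamma=G(R)$. Vectors are rows, $\be_1,\dots,\be_4$ is the standard basis, and $n_{ij}(x)$ are the elementary matrices. For a group $J$, we give $[J]=J(R)\backslash J(K)$ volume one.

Let $U$ be the group of upper unipotent matrices with $u_{12}=0$, and put $\psi_U(u)=\psi(u_{23}+u_{34})$. Let $G_1$ be the stabilizer of $\be_4$ in $G$. The stabilizer of $\be_3\wedge\be_4$ is
\[
H=\{n(\bx)\,\diag(h_1,h_2):\bx\in\mathrm M_2,\ h_1,h_2\in\SL_2\},\qquad n(\bx)=\mat1\bx01.
\]
Put $H_0=H\cap G_1$, $\ba_0=\diag(1/T,1,1,1)$, $\ba_1=\diag(Q/T,1,1/Q,1)$ and $\CY=G(K)\ba_0$.

Let $\varphi\in\pi$ be a smooth vector, spherical outside $S$. It defines a bounded function on $\varGamma\backslash\GL_4(K)$. If $W$ is its Whittaker function on $\GL_4(K)$, then
\begin{equation}\label{eq:Whit}
\int_{[U]}\varphi(ug)\overline{\psi_U(u)}\,du=\sum_{0\ne m\in R}\frac{\lambda(m)}{\RN m^{3/2}}W(\diag(m,1,1,1)g).
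\end{equation}

Fix a smooth bump function $\rho\geqslant0$ on $\bigwedge^2K^4$, positive at $\be_1\wedge\be_4$ and supported very near it. Then fix a similar bump function $f_1$ at the identity of $G(K)$. For $g\in\CY$ and primitive $\bv\in R^4$, define
\[
f(g)=\int_{U(K)}f_1(u\,\ba_0^{-1}n_{12}(-\theta)g)\overline{\psi_U(u)}\,du,\qquad
\varPsi_\bv(g)=\sum_{\substack{\gamma\in U(R)\backslash\varGamma\\ \be_4\gamma=\bv}}f(\gamma g).
\]
The function $f$ is bounded, and $f(ug)=\psi_U(u)f(g)$. Let $g^\flat$ be the $2\times2$ matrix expressing the first two rows of $g$, modulo the last two, in the basis $\be_1,\be_2$. If $f(g)\neq0$, then the fourth row of $g$ is close to $\be_4$, the third is close to $\be_3$ modulo the fourth, and
\begin{equation}\label{eq:supp}
g^\flat=\mat{1/T}{\theta}01\,\omega,\qquad\omega\text{ close to }1.
\end{equation}

For $x$ near $\be_4$, put $\rho^*(x)=\zeta_F^S(3)^{-1}\int_{K^4/Kx}\rho(y\wedge x)\,dy>0$. Define
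\[
w_0(y)=\RN y^{-3/2}\int_{G(K)}W(\diag(y,1,1,1)g)\rho^*(\be_4g)f_1(g)\,dg,
\]
and let $\CS_0(\theta)$ be the sum $\CS(\theta)$ formed with the weight $w_0$. Conjugation by $\ba_0^{-1}$ multiplies the measure of $U(K)$ by $X^2$. Hence unfolding and \eqref{eq:Whit} give
\begin{equation}\label{eq:unfold}
\int_{\varGamma\backslash\CY}\varphi(g)\sum_\bv\rho^*(\bv g)\overline{\varPsi_\bv(g)}\,dg=X^{1/2}\CS_0(\theta).
\end{equation}
In particular, $\CS_0(\theta)\ll X^{3/2}$ for all $\theta$.

From now on, $R^2$ is identified with $R\be_3+R\be_4$. Let $\varTheta=\sum\varPsi_\bv$, the sum being over the primitive $\bv\in R^2$.

\begin{lem}\label{lem:planes}
We have
\[
\CS_0(\theta)\ll\frac XD+\frac{X^{1/2}}Y\sup_k\Big(\int_{[H]}|\varTheta(h\ba_1k)|^2dh\Big)^{1/2}.
\]
Here $k$ ranges over a fixed compact subset of $G(K)$, subject to $(\be_3\wedge\be_4)k\in\mathrm{supp}\,\rho$.
\end{lem}

\begin{proof}
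We first show that
\begin{equation}\label{eq:L2}
\int_{\varGamma\backslash\CY}\sum_\bv|\varPsi_\bv|^2=\int_{G_1(R)\backslash\CY}|\varPsi_{\be_4}|^2\ll X^2.
\end{equation}
Terms with different third rows modulo $\be_4$ have different frequencies along the unipotent matrices of the fourth column. After Parseval's identity and unfolding, we are left with $\sum_{\delta\in\SL_2(R)}f(\diag(\delta,1,1)g)$. In this sum, different second rows of $\delta$ give different frequencies along $n_{13}n_{23}$. A second unfolding leaves $\sum_{x\in R}f(n_{12}(x)g)$, which has $O(1)$ nonzero terms by \eqref{eq:supp}. Since $\int_{U(R)\backslash\CY}|f|^2\ll X^2$, this proves \eqref{eq:L2}.

Next let $\nu(\bv,g)=\sum_{\mathbf y}\rho(Q(\mathbf y\wedge\bv)g)$, where $\mathbf y$ runs over the primitive elements of $R^4/R\bv$. As a function of $p\in[G_1]$, $\nu(\be_4,pg)$ is the primitive Siegel transform on $[\SL_3]$ of $\rho_g(y)=\rho(Q((y,0)\wedge\be_4)g)$. We apply Siegel's mean value formula in its adelic form \cite{Wei}, both to vectors and to independent pairs. It shows that the mean is
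\[
\zeta_F^S(3)^{-1}\int_{K^3}\rho_g=M\rho^*(\be_4g),
\]
and that the independent pairs contribute the square of this to the second moment. The variance is therefore $\zeta_F^S(3)^{-1}\sum_{\epsilon\in R^\times}\int\rho_g(y)\rho_g(\epsilon y)\,dy\ll M$.

The part of $G_1(R)\backslash\CY$ where $\be_4g$ is near $\be_4$ has volume $O(X)$. So \eqref{eq:unfold}, \eqref{eq:L2} and Cauchy--Schwarz give
\[
I:=\int_{\varGamma\backslash\CY}\varphi(g)\sum_\bv\nu(\bv,g)\overline{\varPsi_\bv(g)}\,dg=MX^{1/2}\CS_0(\theta)+O(M^{1/2}X^{3/2}).
\]
The bivectors $\mathbf y\wedge\bv$ form the $\varGamma$-orbit of $\be_3\wedge\be_4$. Unfold this orbit and write $g=h\ba_1k$. Conjugation by $\ba_1^{-1}$ multiplies the measure of $H(K)$ by $X^2/Y^4$, so
\[
I=\frac{X^2}{Y^4}\int_{H(K)\backslash G(K)}\rho((\be_3\wedge\be_4)k)\int_{[H]}(\varphi\overline\varTheta)(h\ba_1k)\,dh\,dk.
\]
As $\varphi$ is bounded, the lemma follows.
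\end{proof}

\section{Fourier Expansion along the Siegel Parabolic}

For primitive $\bv\in R^2$ and $b\in R$, let $\varPsi_\bv^b$ be the subseries of $\varPsi_\bv$ with $\gamma_{21}\gamma_{32}-\gamma_{22}\gamma_{31}=b$. This minor is invariant under $U$ on the left and under $H$ on the right. Expand
\[
\varPsi^b_\bv(n(\bx)g)=\sum_{\varXi\in\mathrm M_2(R)}\varPsi^b_{\bv,\varXi}(g)\psi(\tr\varXi\bx),\qquad
\varPsi^b_{\bv,c}=\sum_{\det\varXi=c}\varPsi^b_{\bv,\varXi}.
\]
A set $\mathcal B\subset R$ in place of $b$ indicates summation over $b\in\mathcal B$. We omit it when $\mathcal B=R$. For $\delta_1,\delta_2\in\SL_2(R)$, the definitions give
\begin{equation}\label{eq:cov}
\varPsi^b_{\bv\delta_2,\,\delta_2^{-1}\varXi\delta_1}(g)=\varPsi^b_{\bv,\varXi}(\diag(\delta_1,\delta_2)g).
\end{equation}

For coprime $d,z\in R$ with $d\neq0$, let $\varPhi^b_{d,z}$ be the subseries of $\varPsi^b_{\be_4}$ with third row $(0,d,z,*)$. Its frequency along $n_{14}n_{24}n_{34}$ is $(0,d,z)$. Choose $\sigma_0=\mat\alpha*dz\in\SL_2(R)$ and put $\sigma=\diag(1,\sigma_0,1)$. Then
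\begin{equation}\label{eq:Phi}
\varPhi^b_{d,z}(g)=\sum_{\substack{\delta\in\SL_2(R)\\ d\delta_{21}=b}}f(\diag(\delta,1,1)\sigma g).
\end{equation}
We have $\sigma n_{12}(x)n_{13}(y)\sigma^{-1}=n_{12}(x')n_{13}(y')$, where $(x,y)=(x',y')\sigma_0$. The term $\delta$ has frequency $\delta_{21}$ in $y'$. In particular,
\begin{equation}\label{eq:Phi2}
\varPhi^b_{d,z}(n_{12}(dy)n_{13}(zy)g)=\psi(by/d)\,\varPhi^b_{d,z}(g).
\end{equation}

\subsection{The Spectrum on the Stabilizer}
Write $u(y)=\mat1y01$ and $u^-(y)=\mat10y1$.

\begin{lem}\label{lem:equiv}
Let $V\in\mathrm M_2(R)$ have second row $\bv$, and suppose that $s=\det(V\varXi)\neq0$. Then, for $y\in K$,
\[
\varPsi^b_{\bv,\varXi}\big(\diag((V\varXi)^{-1}u(y)V\varXi,\,V^{-1}u(y)V)\,g\big)=\psi(by/s)\,\varPsi^b_{\bv,\varXi}(g).
\]
\end{lem}

\begin{proof}
By \eqref{eq:cov}, we may assume that $V=\mat\ell*01$ and $\varXi=\mat{c/d}*0d$, with $s=\ell c$. The matrix in question is then $u_0=n_{12}(yd^2/s)n_{34}(y/\ell)$.

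Only the $\varPhi^b_{d,z}$ contribute to $\varPsi^b_{\bv,\varXi}$. We have $\varPhi^b_{d,z+dj}(g)=\varPhi^b_{d,z}(n_{23}(j)g)$ for $j\in R$. Unfold the sum over $j$, and shift $\bx_{21}$ by $z/d$. This expresses $\varPsi^b_{\bv,\varXi}(g)$ as a linear combination, over $z$ modulo $d$, of the integrals
\[
\int_{\mathrm M_2(K)/\Delta_0}\varPhi'(n(\bx)g)\psi(-\tr\varXi\bx)\,d\bx,\qquad\varPhi'(g)=\varPhi^b_{d,z}(n_{23}(-z/d)g),
\]
where $\Delta_0=\{\bx:\bx_{11}\in R,\ \bx_{21}=0\}$. The function $\varPhi'$ is left invariant under $n_{34}(K)$. By \eqref{eq:Phi2}, it satisfies $\varPhi'(n_{12}(x)g)=\psi(bx/d^2)\varPhi'(g)$. Hence $\varPhi'(u_0g)=\psi(by/s)\varPhi'(g)$. Conjugation by $u_0$ preserves $\Delta_0$, the measure, and $\tr\varXi\bx$, so each integral transforms in the same way.
\end{proof}

\subsection{Support and Mean Square}
Fix $k$ as in Lemma \ref{lem:planes}. Put
\[
\iota(b,a)=(Qb/T,\ Q(b\theta-a))\in K^2.
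\]
Let $B$ be the set of $(b,a)\in R^2$ with $b\neq0$ and with $\iota(b,a)$ in a fixed compact neighbourhood of $(1,0)$. This is the Bohr set of the introduction. Define
\[
\mathfrak m(c,\mathcal B)=\int_{H_0(R)\backslash H(K)}|\varPsi^{\mathcal B}_{\be_4,c}(h\ba_1k)|^2dh=\int_{[H]}\sum_{\bv}|\varPsi^{\mathcal B}_{\bv,c}(h\ba_1k)|^2dh.
\]

\begin{lem}\label{lem:mass}
The function $\varPsi^b_\bv$ vanishes on $H(K)\ba_1k$ unless $(b,a)\in B$ for some $a$. For all $c\in R$,
\[
\mathfrak m(c,\mathcal B)\ll\frac{Y^5}X\sum_{0\neq d\,|\,c}\RN d^{\,2}\ \#\{(b,a)\in B\cap dR^2:b\in\mathcal B\}.
\]
\end{lem}

\begin{proof}
Let $g=h\ba_1k$ have rows $g_i$, and suppose that $f(\gamma g)\neq0$ with $\gamma\in G_1(R)$. Then $g_4$ is close to $\be_4$, and $Qg_3\wedge g_4\in\mathrm{supp}\,\rho$. Hence $Qg_3$ is close to $\be_1$ modulo $g_4$. In particular, $g_3$ is not in the span of the last two rows of $\gamma g$, so $(\gamma_{31},\gamma_{32})\neq(0,0)$. Changing $h$ by an element of $H_0(R)$, we may assume that $\gamma=\diag(\delta,1,1)\sigma$, as in \eqref{eq:Phi}.

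Let $\mathbf r$ be the second row of $(\sigma g)^\flat$. Since $g_3=-d(\sigma g)_2+\alpha(\sigma g)_3$, the vector $-Qd\,\mathbf r$ is close to $(1,0)$. On the other hand, $(-\delta_{21},\delta_{11})\delta=(0,1)$, so \eqref{eq:supp} gives
\[
\mathbf r=(-\delta_{21}/T,\ \delta_{11}-\delta_{21}\theta)\,\omega.
\]
Therefore $(d\delta_{21},d\delta_{11})\in B$, which proves the first assertion. Moreover, $\delta_{21}$ determines $\delta_{11}$, because no nonzero $a\in R$ satisfies $a\preccurlyeq1/Q$.

For the second assertion, let $H_1$ be the group of upper unipotent matrices with zero $(2,3)$ entry. Apply Parseval's identity along the fourth column, and unfold the action of $H_0(R)$ on the third rows. This gives
\[
\mathfrak m(c,\mathcal B)=\sum_{0\ne d|c}\ \sum_{z\in(R/d)^\times}\int_{H_1(R)\backslash H(K)}\Big|\int_{K/R}\varPhi^{\mathcal B}_{d,z}(n_{13}(y)h\ba_1k)\psi(-cy/d)\,dy\Big|^2dh.
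\]

We first integrate over $[H_1]$. This amounts to integrating over $(x',y')\in(K/R)^2$, in the coordinates introduced after \eqref{eq:Phi}. The inner integral retains those frequencies $(j,b')$ in $(x',y')$ for which $\alpha b'-dj=c/d$. There is at most one $j$ for each $b'$. The Fourier coefficient at $(j,b')$ vanishes unless $db'\in\mathcal B$ and $(db',da')\in B$ for some $a'$. In that case, unfolding the second column of $\delta$ bounds it by
\begin{equation}\label{eq:coef}
\int_K|f(\diag(\delta,1,1)n_{12}(x')\sigma g)|\,dx',
\end{equation}
for a single $\delta$ with first column $(a',b')$.

Suppose two points in the support of this integrand differ by $x$. By \eqref{eq:supp}, the conjugate of $u(x)$ by $(\sigma g)^\flat$ is bounded. Up to sign, the entries of this conjugate minus the identity are $x\mathbf r_i\mathbf r_j/\det(\sigma g)^\flat$. As $T\det(\sigma g)^\flat$ is close to $1$, we get $x\preccurlyeq Q^2d^2/T$. Thus \eqref{eq:coef} is $O(Y^2\RN d^{\,2}/X)$.

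The cosets in $H_1(K)\backslash H(K)$ are parametrized by the fourth row $h_{(4)}\in K^2$ of $h$, together with the second row $h_{(2)}\in K^4/Kh_{(4)}$. The invariant measure is a constant times the product of the Haar measures. On the support, $h_{(4)}\ba_1k$ is bounded, which confines $h_{(4)}$ to volume $O(Y)$. Also $(dh_{(2)}+zh_{(3)})\ba_1k$ is bounded modulo $h_{(4)}\ba_1k$. As $h_{(4)}$ determines $h_{(3)}$ modulo $h_{(4)}$, this confines $h_{(2)}$ to volume $O(X/\RN d^{\,3})$.

There are at most $\RN d$ values of $z$. So each pair $(b,a)$ contributes
\[
\ll\RN d\cdot\frac{YX}{\RN d^{\,3}}\Big(\frac{Y^2\RN d^{\,2}}X\Big)^2=\frac{Y^5\RN d^{\,2}}X.\qedhere
\]
\end{proof}

\section{An Uncertainty Principle for $\SL_2$}

Let $s=\ell c\neq0$. Let $\CX$ be the set of chains of lattices $R^2\supset L_1\supset L_2$ with index ideals $(\ell)$ and $(c)$. Here we use column vectors, so that $\SL_2(R/s)$ acts on $\CX$ from the left. This set is a product of local factors. The factor at a prime $p$ dividing $s$ exactly once is $\mathbb P^1(R/p)$.

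Fix such a prime, put $P=\RN p$, and write $\CX=\mathbb P^1(R/p)\times\CX'$. The functions of mean zero on $\mathbb P^1(R/p)$ form the Steinberg representation $\mathrm{St}$, which is irreducible of dimension $P$.

\begin{lem}\label{lem:unc}
Let $s_0$ be the squarefull part of $s$. Let $\mu\geqslant0$ be a measure on $R/s$. Suppose that $L\geqslant P^2$, and that for every $q\,|\,s$, each residue class modulo $q$ has measure $O(Z(1/\RN q+1/L))$. Put $A=\sum_y\mu(y)u(y)$ and $A^-=\sum_y\mu(y)u^-(y)$. Then, on $\mathrm{St}\otimes\ell^2(\CX')$,
\[
\|AA^-A\|^2\ll\RN s^\eps\,Z^6\,\RN s_0\,\frac{1+\RN s/L^2}P.
\]
\end{lem}

\begin{proof}
The operator is a sum of the matrices
\[
\omega=u(y_1)u^-(y_2)u(y_3)=\begin{pmatrix}1+y_1y_2&*\\y_2&1+y_2y_3\end{pmatrix},
\]
with weights $\mu(\omega)=\mu(y_1)\mu(y_2)\mu(y_3)$. The terms with $p\,|\,y_2$ have total weight $O(Z^3/P)$, which is acceptable. Write the sum of the others as $\sum_g\mathrm{St}(g)\otimes A_g$, with $g\in\SL_2(R/p)$. By Schur orthogonality, its squared Hilbert--Schmidt norm is at most
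\[
P^2\sum_g\|A_g\|_{\mathrm{HS}}^2=P^2\sum_{\substack{\omega\equiv\omega'\ (\mathrm{mod}\ p)\\ p\,\nmid\,y_2'}}\mu(\omega)\mu(\omega')\,\mathrm{Fix}_{\CX'}(\omega^{-1}\omega').
\]

Let $q$ be the product of the primes dividing $s/ps_0$ modulo which $\omega\equiv\pm\omega'$. A nonscalar matrix fixes at most two points of a projective line. The factor of $\CX'$ at $s_0$ has $O(\RN s_0^{1+\eps})$ elements. Hence the number of fixed points is $O(\RN s^\eps\,\RN s_0\,\RN q)$.

Write $q=q_1q_2$, with $q_1=(y_2',q)$. Given $\omega'$ and the signs, $y_2$ is determined modulo $pq$, and then $y_1,y_3$ are determined modulo $pq_2$. Put $n_i=\RN q_i$, so that $n_1n_2\leqslant\RN s/P$. The last display is then $O(\RN s^\eps Z^6\RN s_0P^2)$ times the maximum of
\[
n_1n_2\Big(\frac1{n_1}+\frac1L\Big)\Big(\frac1{Pn_1n_2}+\frac1L\Big)\Big(\frac1{Pn_2}+\frac1L\Big)^2.
\]
Since $L\geqslant P^2$, this product is
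\[
\ll\frac1{P^3}+\frac1L\Big(n_2+\frac{n_1n_2}L\Big)\Big(\frac1{P^2n_2^2}+\frac1{L^2}\Big)\ll\frac{1+\RN s/L^2}{P^3}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:smooth}}

\subsection{The Mean Square on a Plane}
Let $r=4$ and $\frh\geqslant X^{1/2}/D$. We claim that
\begin{equation}\label{eq:goal}
\int_{[H]}|\varTheta(h\ba_1k)|^2dh\ll X^{1+\eps}Y^2D^{-2}.
\end{equation}
The left side is $\sum_c\|\varTheta_c\|^2$, where $\varTheta_c=\sum_\bv\varPsi_{\bv,c}$.

By Lemma \ref{lem:lattice}, $\#B\ll C$. The same lemma shows that $B\cap dR^2$ is empty unless $\RN d\ll DC^{1/2}$, and that it has $O(D^2C/\RN d^{\,2})$ elements. Put
\[
Z=D^4,\qquad P=D^{54},\qquad\mathfrak m=X^\eps D^2Y^3,
\]
and let $\mathcal P$ be the set of prime ideals of $R$ with norm in $(P/2,P]$. For $(b,a)\in B$, only $O(1)$ of these primes divide $b$. Hence Lemma \ref{lem:mass} gives, for $0\ne c\preccurlyeq T$ and any $\mathcal B$,
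\begin{equation}\label{eq:masses}
\mathfrak m(c,\mathcal B)\ll\mathfrak m,\qquad\sum_{p\in\mathcal P}\mathfrak m(c,pR)\ll\mathfrak m,\qquad\mathfrak m(0,R)\ll DC^{1/2}\mathfrak m.
\end{equation}

Call $\bv\in R^2$ \emph{active} at $h$ if $\bv h\ba_1k\in\be_4\,\mathrm{supp}f_1$. Only active vectors contribute. Two active vectors have determinant $\ell\preccurlyeq Q$. A primitive active $\bv$ and the value of $\ell$ leave $O(1)$ choices for the other vector, since two choices differ by a bounded multiple of $\bv$. Therefore, if
\[
J(\ell,c)=\int_{[H]}\sum_{\det(\bv',\bv)=\ell}(\varPsi_{\bv,c}\overline{\varPsi_{\bv',c}})(h\ba_1k)\,dh,
\]
then
\begin{equation}\label{eq:triv}
J(\ell,c)\ll\mathfrak m(c,R),\qquad\|\varTheta_c\|^2\ll Y\mathfrak m(c,R).
\end{equation}
In particular, $c=0$ contributes $O(X^{1+\eps}Y^2D^3C^{-1/2})$, which is acceptable.

Next we truncate $c$. The function $\bx\mapsto\varPsi_{\bv,\varXi}(h\ba_1n(\bx)k)$ is a multiple of a character whose frequency matrix has determinant $cQ^2/T$. At a finite place $v\in S$, smoothness of $f_1$ forces $\|c\|_v\ll1$. At an archimedean place we apply powers of $\det(\partial/\partial\bx)$. These replace $f_1$ by its derivatives, for which Lemma \ref{lem:mass} still holds. Up to a negligible error, we may thus assume that $0\neq c\preccurlyeq X^\eps T/Q^2$. After renaming $\eps$, there are $O(X^\eps C)$ such $c$.

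Sort the vectors $\bv$ by their images in $\mathbb P^1(R/p)$, apply Cauchy--Schwarz, and average over $p\in\mathcal P$. Separating $\ell=0$, we obtain
\begin{equation}\label{eq:classes}
\sum_c\|\varTheta_c\|^2\ll X^\eps PC\mathfrak m+\log X\sum_{p\in\mathcal P}\sum_c\sum_{\substack{0\neq\ell\preccurlyeq Q\\p\,|\,\ell}}|J(\ell,c)|.
\end{equation}
The first term is acceptable. In the second, each ideal $(s)=(\ell c)$ occurs $O(X^\eps)$ times and has norm $O(X^{1+\eps}/Y)$.

Choose an even $\phi_1\geqslant0$ in $C_c^\infty(K^2)$ such that $\phi=\phi_1*\phi_1$ is at least $1$ on the compact set defining $B$. Let $\beta(q)$ count the $(b,a)\in R^2$ with $\iota(b,a)\in\mathrm{supp}\,\phi$ and $q\,|\,b$. Call $s$ \emph{good} if
\[
\RN s\geqslant\frac X{YZ},\qquad\RN s_0\leqslant Z^2,\qquad\beta(q)\leqslant Z\Big(1+\frac C{\RN q}\Big)\ \text{ for all }q\,|\,s.
\]
Each of the first two conditions fails for $O(X^{1+\eps}/YZ)$ ideals.

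For the third condition, Lemma \ref{lem:lattice} gives $\beta(1)\ll C$, and $(0,0)$ is the only counted pair with $b=0$. Hence $\sum_q(\beta(q)-1)\ll X^\eps C$. A divisor $q$ violating the condition has $1/\RN q\leqslant(\beta(q)-1)/ZC$. So the sum of $1/\RN q$ over all such $q$ is $O(X^\eps/Z)$, and this condition also fails for $O(X^{1+\eps}/YZ)$ ideals. By \eqref{eq:triv}, the $s$ that are not good contribute $O(X^{1+\eps}Y^2D^2/Z)$ to \eqref{eq:classes}, as required.

Now let $s$ be good. Since $\RN p>Z^2$, the prime $p$ divides $s$ exactly once. Write $\varPsi_{\bv,c}=\varPsi_{\bv,c}^{pR}+\varPsi_{\bv,c}^{\mathcal B}$, with $\mathcal B=R\smallsetminus pR$. By Cauchy--Schwarz and \eqref{eq:masses}, the terms involving $\varPsi^{pR}$ contribute
\[
\ll X^\eps C\,(Y/P)\,P^{1/2}\,\mathfrak m\ll X^{1+2\eps}Y^2D^2P^{-1/2}.
\]
Let $J^*(\ell,c)$ be the remaining part of $J(\ell,c)$.

Let $V$ be the matrix with rows $\bv',\bv$. The group $\SL_2(R)^2$ acts freely on the pairs $(V,\varXi)$ of determinants $(\ell,c)$, by $(V,\varXi)\mapsto(V\delta_2,\delta_2^{-1}\varXi\delta_1)$. Its orbits correspond to the chains $R^2\supset VR^2\supset V\varXi R^2$ in $\CX$. For $\mathbf y_1,\mathbf y_2\in\mathrm M_2(K)$ of determinants $s$ and $\ell$, put
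\[
\CF(V,\varXi)=\varPsi^{\mathcal B}_{\bv,\varXi}\big(\diag((V\varXi)^{-1}\mathbf y_1,V^{-1}\mathbf y_2)\ba_1k\big),
\]
with the value zero if $\bv$ is not primitive. Define $\CF^-$ in the same way, with $\bv'$ in place of $\bv$. By \eqref{eq:cov}, these are functions on $\CX$. Parseval's identity in $\bx$ and unfolding give
\[
J^*(\ell,c)=\iint\langle\CF,\CF^-\rangle_{\ell^2(\CX)}\,d\mathbf y_1d\mathbf y_2.
\]
We may restrict the integral to the set where both vectors are active, which is a condition on $\mathbf y_2$ alone. On that set, refolding as in \eqref{eq:triv} shows that $\iint(\|\CF\|^2+\|\CF^-\|^2)\ll\mathfrak m$.

By Lemmas \ref{lem:equiv} and \ref{lem:mass}, $\CF$ is a sum of eigenfunctions of $u(R)$. Their characters are $y\mapsto\psi(\pm by/s)$, with $(b,a)\in B$ and $p\nmid b$. Replacing $V$ by $\mat0{-1}10V$ gives the same statement for $\CF^-$ and $u^-(R)$. These characters are nontrivial on $(s/p)R$, which acts only on the factor $\mathbb P^1(R/p)$. Hence both functions lie in $\mathrm{St}\otimes\ell^2(\CX')$.

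Define $\mu$ on $R/s$ by
\[
\mu(y)=\frac1{\RN s}\sum_{(b,a)\in R^2}\phi(\iota(b,a))\psi(by/s).
\]
By Poisson summation, $\mu\geqslant0$. Its Fourier coefficients are nonnegative, and are at least $1$ at the characters above. So $A$ and $A^-$ are positive operators, and $\CF=A\CF_1$, $\CF^-=(A^-)^{1/2}\CF_2$, with $\|\CF_1\|\leqslant\|\CF\|$ and $\|\CF_2\|\leqslant\|\CF^-\|$. It follows that
\[
|\langle\CF,\CF^-\rangle|\leqslant\|AA^-A\|^{1/2}\|\CF\|\,\|\CF^-\|.
\]

For $q\,|\,s$, a residue class modulo $q$ has $\mu$-measure
\[
\ll\beta(s/q)/\RN q\leqslant Z(1/\RN q+C/\RN s).
\]
Thus Lemma \ref{lem:unc} applies with $L=\RN s/C\geqslant Y/Z=P^2$. As $\RN s/L^2\leqslant ZM$, it gives
\[
\|AA^-A\|^{1/2}\ll X^\eps(Z^9M/P)^{1/4}=X^\eps D^{-4}.
\]
The terms $J^*$ therefore contribute $O(X^\eps(X/Y)D^{-4}\mathfrak m)$ to \eqref{eq:classes}. This proves \eqref{eq:goal}.

\subsection{The Case $r=4$}
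By Lemma \ref{lem:planes} and \eqref{eq:goal}, $\CS_0(\theta)\ll X^{1+\eps}/D$ whenever $\frh(\theta)\geqslant X^{1/2}/D$. We deduce that, for all $\theta$,
\begin{equation}\label{eq:final}
\CS(\theta)\ll X^{1+\eps}/D.
\end{equation}
For $\frh(\theta)\leqslant X^{1/2+\eps}/D$, this is Lemma \ref{lem:major}.

Otherwise, by a partition of unity, we may assume that $w$ is supported in a small neighbourhood of a point $y_0$. Choose $\varphi$ with $W(\diag(y_0,1,1,1))\neq0$, and $f_1$ with sufficiently small support. Then $w_0$ does not vanish on $\mathrm{supp}\,w$. Fourier inversion for $w/w_0$ gives
\[
\CS(\theta)=\int_K\kappa(\xi)\,\CS_0(\theta+\xi/T)\,d\xi,
\]
with $\kappa$ a Schwartz--Bruhat function. We have $\frh(\theta+\xi/T)\gg\frh(\theta)\prod_v(1+\|\xi\|_v)^{-1}$. So the bound for $\CS_0$ applies outside a tail. On the tail, the bound $\CS_0\ll X^{3/2}$ and the rapid decay of $\kappa$ suffice. This proves \eqref{eq:final}.

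\subsection{Arbitrary Rank}
By Lemma \ref{lem:major}, we may assume that $\frh\geqslant X^{1/r}$. Since $\lambda\log\RN=\lambda*\varLambda_\pi$, we have
\[
\CS(\theta)\log X=\sum_{m}(\lambda*\varLambda_\pi)(m)\psi(\theta m)w(m/T)+O(X).
\]
Split the norm of the argument of $\lambda$ into dyadic ranges $[E,2E)$. By \eqref{eq:RS}, each range contributes $O(X)$. If $\log^5X\leqslant E\leqslant X/\log^5X$, Lemma \ref{lem:bilinear} improves this to $O(X/\log^2X)$. There are $O(\log\log X)$ other ranges. Hence $\CS(\theta)\ll X\log\log X/\log X$.

\subsection{Return to the Ideal $\frc$}\label{sec:return}
Sort the terms in Theorem \ref{thm:smooth} by the $S$-part $\mathfrak s$ of $\gamma\frc^{-1}$. Those with a given $\mathfrak s$ add up to $A_\pi(\mathfrak s)\CS(-\theta,t_{\mathfrak s})$, where $\RN t_{\mathfrak s}=X/\RN(\frc\mathfrak s)$. The weight is $w$ times the characteristic function of the local units at the finite places of $S$. By \eqref{eq:LRS}, $\sum_{\mathfrak s}|A_\pi(\mathfrak s)|\RN\mathfrak s^{-1/2}$ converges. Summing the two bounds above over $\mathfrak s$ proves Theorem \ref{thm:smooth}.

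\section{Proofs of Theorems \ref{thm:main} and \ref{thm:primes}}

\subsection{Removal of the Weight}
As in \cite{LY,Qi}, we absorb the cutoff into the additive character. The characteristic function of $\frc\cap T\varPi$ is an integral of characters $e(\Tr(x\gamma))$ against a product of $N$ Dirichlet kernels. This product has $L^1$-norm $O(\log^N2T)$.

Insert a dyadic partition of unity on $F_\infty^\times$. Since $|\RN\gamma|\gg1$, only $O(\log^N2T)$ of its pieces meet the range of summation, and each has $|\RN t|\ll T^N$. Theorem \ref{thm:smooth}, with $\theta+x$ in place of $\theta$, now gives Theorem \ref{thm:main}.

\subsection{Sums over Primes}
By \eqref{eq:LRS}, the powers of any one prime contribute $O(X^{1/2})$. As in \S\ref{sec:return}, it thus suffices to treat $\sum_{m\in R}\varLambda_\pi(m)\psi(\theta m)w(m/T)$. Put $\mathcal L=(\log X)^{2A+6}$.

Suppose that $\frh>\mathcal L$. Split $\mu_\pi=\mu^\leqslant+\mu^>$ and $\varLambda_\pi=\varLambda^\leqslant+\varLambda^>$ at the norm $E_0=X^{1/5000}$. Vaughan's identity reads
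\[
\varLambda_\pi=\varLambda^\leqslant+\mu^\leqslant*(\lambda\log\RN)-\mu^\leqslant*\varLambda^\leqslant*\lambda+\varLambda^>*(\mu^>*\lambda).
\]
The first term does not contribute. The next two contribute $O(E_0^4X^{1+\eps}/D)$, by \eqref{eq:LRS} and the bound \eqref{eq:final} for $\CS(\theta k,T/k)$ with $\RN k\leqslant E_0^2$. By Lemma \ref{lem:bilinear} and \eqref{eq:RS}, the last contributes $O(X(E_0^{-1}+\frh^{-1})^{1/2}\log^3X)$. All of these are acceptable.

Suppose that $\frh\leqslant\mathcal L$. Discard the powers of primes dividing the modulus $q$ of Lemma \ref{lem:major}. Use \eqref{eq:Mellin} with $m_0=1$ and with $-L'/L$ in place of $L$, at $s=1+1/\log X$. By \eqref{eq:decay}, the characters with $\mathfrak C(\chi)>\mathcal L^2$ contribute $O(X(\log X)^{-A})$.

For the others we use the theorem of Harcos and Thorner \cite{HT}. It states that for each $\eta>0$ there is $c>0$ such that, for all unitary Hecke characters $\chi$,
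\[
|L(\sigma,\pi\otimes\chi)|\geqslant c\,\mathfrak C(\chi)^{-\eta}\qquad\text{whenever }\sigma\geqslant1-c\,\mathfrak C(\chi)^{-\eta}.
\]
In this region, $L'/L\ll\mathfrak C(\chi)^{O(1)}$ by the convexity bound. Taking $\eta$ small, we may move the remaining contour to real part $1-(\log X)^{-1/2}$, where it contributes $O(X\mathcal L^{O(1)}e^{-\sqrt{\log X}})$. The horizontal segments are negligible by \eqref{eq:decay}. This proves Theorem \ref{thm:primes}.

\appendix
\section{Lattice Points over Number Fields}

\begin{lem}\label{lem:lattice}
Let $t\in K^\times$. The number of nonzero $z\in L_\theta$ with $z\preccurlyeq t$ is $O(\RN t/\frh+\RN t^{\,2}/X)$. There are none unless $\RN t\gg\frh$.
\end{lem}

\begin{proof}
The second assertion follows from the definition of $\frh$. For the first, we may therefore assume that $\RN t\gg\frh$.

Suppose that all the points lie in $Rz_0$ for some $z_0\in L_\theta$. Let $y_v$ be the larger coordinate of $z_0$ at $v$, so that $\RN y\geqslant\frh$. Then $mz_0\preccurlyeq t$ implies $m\preccurlyeq t/y$. This has $O(1+\RN t/\frh)$ solutions.

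Otherwise two of the points are linearly independent. As $K/R$ is compact, $L_\theta$ then has a fundamental domain consisting of points $z\preccurlyeq t$. Its volume is $X$. Its translates by the points being counted are disjoint and lie in a set of volume $O(\RN t^{\,2})$.
\end{proof}

\begin{thebibliography}{BLM}
\bibitem[BLM]{BLM} V. Blomer, X. Li and S. D. Miller. A spectral reciprocity formula and non-vanishing for $L$-functions on $\GL(4)\times\GL(2)$. arXiv:1705.04344.
\bibitem[BP]{BP} V. Blomer and A. Pascadi. Bilinear forms with Kloosterman sums via quadratic characters. arXiv:2607.24311.
\bibitem[BH]{BH} C. Bushnell and G. Henniart. An upper bound on conductors for pairs. \emph{J. Number Theory} 65, 1997.
\bibitem[CS]{CS} D. Chatzakos and E. Sofos. Square-root cancellation for sums of coefficients of $\GL(m)$-automorphic forms over values of random polynomials. arXiv:2606.15900.
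\bibitem[FG]{FG} \'E. Fouvry and S. Ganguly. Strong orthogonality between the M\"obius function, additive characters and Fourier coefficients of cusp forms. \emph{Compos. Math.} 150, 2014.
\bibitem[HT]{HT} G. Harcos and J. Thorner. A new zero-free region for Rankin--Selberg $L$-functions. \emph{J. Reine Angew. Math.} 822, 2025.
\bibitem[IK]{IK} H. Iwaniec and E. Kowalski. \emph{Analytic number theory}. Amer. Math. Soc., 2004.
\bibitem[JS1]{JS1} H. Jacquet and J. Shalika. On Euler products and the classification of automorphic representations I. \emph{Amer. J. Math.} 103, 1981.
\bibitem[JS2]{JS2} H. Jacquet and J. Shalika. Exterior square $L$-functions. In \emph{Automorphic forms, Shimura varieties, and $L$-functions II}. Academic Press, 1990.
\bibitem[JLW]{JLW} Y. Jiang, G. L\"u and Z. Wang. Exponential sums with multiplicative coefficients without the Ramanujan conjecture. \emph{Math. Ann.} 379, 2021.
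\bibitem[LY]{LY} X. Li and M. P. Young. Additive twists of Fourier coefficients of symmetric-square lifts. \emph{J. Number Theory} 132, 2012.
\bibitem[MZ]{MZ} Q. Ma and R. Zhang. Cancellation in sums over special sequences on $\GL_m$ and their applications. Published online, Cambridge Univ. Press, 2025.
\bibitem[Mil]{Mil} S. D. Miller. Cancellation in additively twisted sums on $\GL(n)$. \emph{Amer. J. Math.} 128, 2006.
\bibitem[MV]{MV} H. L. Montgomery and R. C. Vaughan. Exponential sums with multiplicative coefficients. \emph{Invent. Math.} 43, 1977.
\bibitem[MS]{MS} W. M\"uller and B. Speh. Absolute convergence of the spectral side of the Arthur trace formula for $\GL_n$. \emph{Geom. Funct. Anal.} 14, 2004.
\bibitem[Pas]{Pas} A. Pascadi. Non-abelian amplification and bilinear forms with Kloosterman sums. arXiv:2511.08445.
\bibitem[Qi]{Qi} Z. Qi. Cancellation in the additive twists of Fourier coefficients for $\GL_2$ and $\GL_3$ over number fields. \emph{Amer. J. Math.} 141, 2019.
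\bibitem[SX]{SX} P. Sarnak and X. Xue. Bounds for multiplicities of automorphic representations. \emph{Duke Math. J.} 64, 1991.
\bibitem[Sha]{Sha} F. Shahidi. On certain $L$-functions. \emph{Amer. J. Math.} 103, 1981.
\bibitem[Shk]{Shk} I. D. Shkredov. Modular hyperbolas and bilinear forms of Kloosterman sums. \emph{J. Number Theory} 220, 2021.
\bibitem[Sun]{Sun} W. Sun. Sarnak's conjecture for nilsequences on arbitrary number fields and applications. arXiv:1902.09712.
\bibitem[Ven]{Ven} K. Venkatasubbareddy. Orthogonality relation between $\GL(3)$ coefficients and additive characters with linear and non-linear phases. arXiv:2610.18928.
\bibitem[Wei]{Wei} A. Weil. \emph{Adeles and algebraic groups}. Birkh\"auser, 1982.
\bibitem[Wil]{Wil} J. R. Wilton. A note on Ramanujan's arithmetical function $\tau(n)$. \emph{Proc. Cambridge Philos. Soc.} 25, 1929.
\end{thebibliography}

\end{document}
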